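\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf Z}
\newcommand{\R}{\mathbf R}
\newcommand{\HH}{\mathbf H}
\newcommand{\E}{\mathbf E}
\newcommand{\p}{\mathbf P}
\newcommand{\bT}{\mathbf T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cK}{\mathcal K}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\sC}{\mathsf C}
\newcommand{\sH}{\mathsf H}
\newcommand{\q}{\mathfrak q}
\newcommand{\geo}{\mathrm{geo}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lr}{\leftrightarrow}
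\DeclareMathOperator{\SLE}{SLE}
\DeclareMathOperator{\CLE}{CLE}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Power-law normalization on planar critical percolation]{Power-law normalization of random walk and the intrinsic metric on planar critical percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\DJ ankovi\'c, Markering, Miller and Yuan proved that large critical percolation clusters on the triangular lattice, equipped with the chemical distance or the effective resistance, converge to the $\CLE_6$ gaskets after division by implicit constants of size $n^{\beta+o(1)}$. We show that these constants are asymptotic to $cn^\beta$. Hence the metrics, the volume measure and the random walk all converge when normalized by exact powers of $n$. Along the way we prove a power-law rate for the convergence of the percolation loops to $\CLE_6$, and we show that the one-arm probability is $cn^{-5/48}(1+O(n^{-c'}))$.
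\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Overview}

Colour the sites of the triangular lattice $\bT$ open or closed, independently and with equal probability. Each cluster carries two natural metrics:
\begin{enumerate}
\item[(i)] the \emph{chemical distance}, which is its graph metric, and
\item[(ii)] the \emph{effective resistance}, which governs the random walk on it.
\end{enumerate}
\DJ ankovi\'c, Markering, Miller and Yuan \cite{DMMY} proved that these converge to the $\CLE_6$ metrics of Miller and Yuan \cite{MY1,MY2}. In each case the normalizing constant $\q_n$ is a quantile of a crossing distance, and they show that $\q_n=n^{\beta+o(1)}$. This leaves room for a slowly varying factor, such as a power of $\log n$, which the limit cannot detect. We prove that there is no such factor.

\subsection{Related work}

\subsubsection{Distances and resistances}
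The growth of the planar chemical distance is the subject of \cite[Problem~3.3]{Sch}. Aizenman and Burchard \cite{AB} showed that it is superlinear by a power. To our knowledge, the sharpest earlier asymptotics for either metric are those of \cite{DMMY}. In high dimensions, limits with exact power normalizations are proved in \cite{BH} for the cluster and in \cite{CCF} for the walk.

\subsubsection{Rates of convergence}
Power-law rates are known for Cardy's formula \cite{BCL,MNW}, and Binder and Richards \cite{BR} proved one for a single exploration path. Du, Gao, Li and Zhuang \cite{DGLZ} deduced sharp asymptotics for the half-plane and polychromatic arm probabilities, answering most of \cite[Problem~3.1]{Sch}. They left open the planar one-arm probability, and they identified a rate for the whole loop ensemble or the radial exploration as the missing input.

\subsubsection{Other models}
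Cao and Chen \cite{CC} proved that renormalized resistances converge on Sierpi\'nski carpets, a deterministic counterpart of our result. Ding and Gwynne \cite{DG} compared different scales to determine the normalizing constants of Liouville first passage percolation up to logarithmic factors. The ideas that we borrow are credited in Section~\ref{sec:outline}.

\subsection{Main results}

We use the notation of \cite{DMMY}. Coordinates are taken along two lattice directions, and $\Lambda_n=n^{-1}\bT\cap[0,1)^2$. Let $\cX_n^{(m)}$ be the cluster of $\Lambda_n$ with the $m$th largest diameter, and let $\pi_n$ be its inclusion in the plane. Let $D_n^\geo$ and $D_n^\res$ be its chemical distance and effective resistance. The corresponding $\CLE_6$ gasket is $\cX^{(m)}$, with projection $\pi$. We write $\q_n^\geo,\q_n^\res$ for the normalizing constants of \cite[Theorem~1.1]{DMMY}, and $\beta^\geo,\beta^\res$ for the scaling exponents of the limiting metrics.

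\begin{thm}\label{thm:main}
For each $\star\in\{\geo,\res\}$ there is a constant $c^\star\in(0,\infty)$ such that
\begin{equation}\label{eq:main}
\q_n^\star=(c^\star+o(1))\,n^{\beta^\star}\qquad\text{as }n\to\infty.
\end{equation}
Moreover, there are deterministic multiples $d^\star$ of the $\CLE_6$ metric and $\mu$ of the gasket measure such that, for every $m$,
\[
\Big(\cX_n^{(m)},\ n^{-\beta^\star}D_n^\star,\ n^{-91/48}\sum_{x\in\cX_n^{(m)}}\delta_x,\ \pi_n\Big)\longrightarrow\big(\cX^{(m)},d^\star,\mu^{(m)},\pi\big)
\]
in law, for the Gromov--Hausdorff--Prokhorov-function topology.
\end{thm}

\begin{cor}\label{cor:cross}
Let $S_n$ be the chemical distance or the effective resistance between two opposite sides of $\Lambda_n$, conditioned on these sides being connected, and let $\beta$ be the corresponding exponent. The mean of $S_n$ and each fixed quantile of $S_n$ lie between two constant multiples of $n^\beta$ for large $n$.
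\end{cor}

\begin{cor}\label{cor:walk}
In the setting of \cite[Theorem~1.5]{DMMY}, the walk on $\cX_n^{(m)}$ that crosses each edge at rate $n^{91/48+\beta^\res}$ converges to the $\CLE_6$ Brownian motion run at a deterministic constant speed.
\end{cor}

The proof needs a quantitative form of the convergence to $\CLE_6$. Identify sites with hexagons. A \emph{lattice domain} is a simply connected domain whose closure is a finite union of hexagons. Given a finite set $P$ of \emph{punctures} and a collection of loops avoiding $P$, let $Y_P$ be the multiset of free homotopy classes in $\R^2\setminus P$ of those loops that surround at least two punctures.

\begin{thm}\label{thm:loops}
There are $c,C>0$ such that the following holds. Let $\Omega$ be a lattice domain of mesh $1/n$ and diameter at most $1$, with monochromatic boundary conditions. Let $P\subset\Omega$ avoid the edges of the hexagons, and suppose that its points are at distance at least $\delta$ from each other and from $\partial\Omega$. Then the laws of $Y_P$ for the percolation interfaces and for the nested $\CLE_6$ in $\Omega$ are within total variation distance $C\delta^{-1}n^{-c}$.
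\end{thm}

\begin{cor}\label{cor:arm}
Let $A_1(n)$ be the probability that an open path of $\bT$ joins the box of radius $1$ to the boundary of the concentric box of radius $n$. There are $c_1,c>0$ such that $A_1(n)=c_1n^{-5/48}(1+O(n^{-c}))$.
\end{cor}

\subsection{Discussion}

\subsubsection*{Error terms} We obtain no rate in \eqref{eq:main}. Our induction starts from the convergence theorem of \cite{DMMY}, which is not quantitative.

\subsubsection*{Values of the exponents} We do not determine $\beta^\geo$ or $\beta^\res$. In particular, we do not settle the planar Alexander--Orbach conjecture.

\subsection*{Outline}
Section~\ref{sec:prelim} lists the results that we use. Section~\ref{sec:outline} reduces Theorem~\ref{thm:main} to a few propositions. Section~\ref{sec:loops} proves Theorem~\ref{thm:loops}, and Section~\ref{sec:conn} applies it to connection events. Sections~\ref{sec:resample} and~\ref{sec:boot} compare the metrics on two lattices.

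\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}\label{sec:notation}

Outside Section~\ref{sec:loops}, distances are measured in the maximum norm of the lattice coordinates. We write $A^{+t}$ for the closed $t$-neighbourhood of $A$, and $B(x,t)=\{x\}^{+t}$. For a box $b$, the box $kb$ is concentric and $k$ times as large. A \emph{dyadic} number is an integer power of $2$. All configurations are examined in a bounded region. Constants $c,C>0$ may depend on its size and may change from line to line.

Fix a large integer $\mathsf m$, to be specified in Section~\ref{sec:glue}. For dyadic $\rho$, a \emph{$\rho$-event} is an event
\[
E=\{A\lr A'\text{ in }U\}
\]
that an open path in $U$ joins two disjoint subsets $A,A'$ of $U$. Each of the three sets is required to be a union of at most $\mathsf m$ closed rectangles with corners in $\rho\Z^2$. The rectangles of $A$ and $A'$ may be segments. A site counts as being in one of these sets if its hexagon meets the set. There are at most $C\rho^{-C}$ such events. We write $E^{+t}$ for the event obtained by replacing the three sets by their $t$-neighbourhoods.

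Let $\rho\ll r$ be dyadic. Cut the lines of the grid $r\Z^2$ into segments of length $\rho$, called \emph{ports}. A configuration is \emph{$(\rho,r)$-regular} if, for every port $e$, all open paths in $e^{+r}$ from $e^{+\rho}$ to $\partial e^{+r}$ are connected to each other in $e^{+r}$. A port $e$ is \emph{occupied} if it is joined to $\partial e^{+10r}$ by an open path. Its \emph{representative} $x_e$ is then the lexicographically first site of $e$ at which such a path starts.

\subsection{Arm exponents}

We use the Harris, BK and Russo--Seymour--Welsh (RSW) inequalities freely. For $1/n\le r\le R$, an annulus of radii $r,R$ is crossed by one arm, by four alternating arms, or by three disjoint arms in a half-plane with probability at most
\begin{equation}\label{eq:arms}
C(r/R)^c,\qquad C(r/R)^{6/5},\qquad C(r/R)^{19/10},
\end{equation}
respectively \cite{SW,Nol}. A port at which regularity fails has four alternating arms. Hence
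\begin{equation}\label{eq:reg}
\p[\text{not $(\rho,r)$-regular}]\le Cr^{-11/5}\rho^{1/5}.
\end{equation}

\begin{lem}\label{lem:stab}
If $E$ is a $\rho$-event and $1/n\le t\le\rho/10$, then $\p[E^{+t}\setminus E]\le C\rho^{-C}t^c$.
\end{lem}

\begin{proof}
Put $u=t^{1/4}$. We may assume $u\le\rho/100$. Except with probability $C\rho^{-2}(u/\rho)^c$, no open path of diameter $\rho/4$ comes within $2u$ of $\rho\Z^2$. Shrink the three sets to their original size, first $A$ and $A'$ and then $U$, by deleting boxes of side $t$ in order along each side. Deleting a box within $u$ of $\rho\Z^2$ cannot destroy the connection. If another deletion destroys it, then three disjoint arms run in a half-plane from the deleted box to distance $u/2$. At a side of $U$ these are two open arms and a closed arm separating them. At a side of $A$ or $A'$ they are an open arm and two closed arms shielding it. The total probability of this is at most $C\rho^{-1}t^{-1}(t/u)^{19/10}$.
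\end{proof}

\subsection{Percolation convergence results}

The \emph{continuum model} in a simply connected domain with monochromatic boundary is the nested $\CLE_6$. If the boundary has an open and a closed arc, it is a chordal $\SLE_6$ between the colour changes, together with conditionally independent nested $\CLE_6$'s in the complementary components.

\begin{enumerate}
\item[(P1)] (\cite{Smi,CN,She}) The continuum model is conformally invariant. In Jordan domains it is the limit in law of the percolation interfaces, for the uniform metric on curves. It is locally finite and almost surely avoids any given point. It has the following Markov property. Run the $\SLE_6$ exploration up to a fixed capacity time, between the colour changes if there are any and between any two boundary points otherwise, with an open arc on its left. The conditional law in the remaining domain is the continuum model in which the left side of the hull is open, the right side is closed, and the rest of the boundary keeps its colour.
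\item[(P2)] (\cite[Section~2.3]{GPS}, \cite[Theorem~6.10]{HS}, \cite[Theorem~1.19]{SS}) The loops converge jointly with the crossing events of any countable family of quads. Given finitely many lines, the limiting loops are almost surely determined by the crossings of a dense countable family of quads avoiding these lines.
\end{enumerate}
By (P1), $Y_P$ converges in law for every fixed $P$.

\subsection{The percolation metrics}

Fix one of the two metrics and drop the superscript. For a half-open box $U$, let $D_U$ be the metric on the graph of open sites of $U$. We use the following results of \cite{DMMY}.

\begin{enumerate}
\item[(M1)] (Section~10) For every integer $R\ge1$, $\q_{Rn}/\q_n\to R^\beta$. Here $\beta^\res\in[3/4,4/3]$, and $\beta^\geo\in(1,2]$ by \cite{AB}.
\item[(M2)] (Proposition~7.1) For every $\alpha$, with probability $1-O(M^{-\alpha})$ uniformly in large $n$, any two sites joined by an open path in $[\frac13,\frac23]^2$ satisfy $D_{[0,1)^2}\le M\q_n$.
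\item[(M3)] (Theorem~1.1, Propositions~3.1--3.2 and Section~8) The spaces $(\cX^{(m)}_n,\q_n^{-1}D_n,\pi_n)$, $m\ge1$, converge in law jointly with each other and with the interface loops. Each limit is the compact gasket $\cX^{(m)}$, equipped with a true metric for which $\pi$ is continuous.
\end{enumerate}

We treat both metrics through a seminorm. Set
\[
(p,a_n,\gamma)=(\infty,\q_n,\beta)\ \text{ for the chemical distance},\qquad
(p,a_n,\gamma)=(2,\sqrt{\q_n},\beta/2)\ \text{ for the resistance}.
\]
For a function $f$ on the open sites of $U$, let $\|f\|_U$ be the $\ell^p$ norm of its increments along edges between open sites of $U$. Then
\[
\varrho_U(x,y):=\sup\{f(x)-f(y):\|f\|_U\le1\}
\]
equals $D_U$ in the first case and $\sqrt{D_U}$ in the second. We have $3/8\le\gamma\le2$. By (M1), for every $\zeta>0$,
\begin{equation}\label{eq:potter}
C_\zeta^{-1}L^{\gamma-\zeta}\le a_{Lm}/a_m\le C_\zeta L^{\gamma+\zeta}\qquad\text{for dyadic }L\ge1\text{ and large }m.
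\end{equation}

\section{Outline of the proof}\label{sec:outline}

We show that, for large $n$ and $n'$, the ratio $a_{Mn'}/a_{Mn}$ stays close to $a_{n'}/a_n$ along a sequence $M\to\infty$. By (M1) it tends to $(n'/n)^\gamma$, so $\log(a_n/n^\gamma)$ is a Cauchy sequence. The ratio is nearly conserved because an inequality between the seminorms of two configurations passes from small boxes to a large box with almost no loss, provided that the configurations have the same connectivity.

\subsection{Matching the connectivity}

\begin{prop}\label{prop:tv}
For $n'\ge n$, the joint laws of all $\rho$-events at meshes $1/n$ and $1/n'$ are within total variation distance $C\rho^{-C}n^{-c}$.
\end{prop}

This follows from Theorem~\ref{thm:loops}. To prove that theorem we replace percolation by the continuum model, one short piece of exploration at a time. Each piece is coupled by the Skorokhod embedding method of \cite{LSW04,BJK,BR}. We give the details because we need estimates that are uniform in the domain. Encoding loops by homotopy classes is an idea of \cite{DKKMO}.

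We also need a quantitative form of the Schramm--Smirnov gluing theorem. It is obtained from (P2) by a sum over nested annuli, in the spirit of \cite{GPS10}.

\begin{prop}\label{prop:glue}
Let $\tau\le\rho$ be dyadic and let $E$ be a $\rho$-event. There is a Boolean function $\hat E$ of $\tau$-events, each supported in the interior of a single square of the grid $\rho\Z^2$, such that $\p[E\triangle\hat E]\le C\rho^{-C}\tau^c$ whenever $n\tau$ is a positive integer. The function does not depend on $n$.
\end{prop}

\subsection{Comparing the metrics}

Fix integers $1\ll A_1\ll A_2\ll A_3\ll A_4$, each large in terms of the previous ones. A \emph{level} is a large dyadic number $K$. At level $K$, let $w$ be the largest dyadic number not exceeding $K^{-1/50}$, and put
\[
r=K^{-A_1},\quad s=2^{10}r,\quad \rho=K^{-A_2},\quad\tau=K^{-A_3},\quad Q_j=[-jw,1+jw)^2 .
\]
At this level we only consider $n,n'$ divisible by $K^{A_4}$. Ports and regularity refer to $(\rho,r)$. The \emph{cells} are the half-open squares of the grid $s\Z^2$ in $[-1,2]^2$. The \emph{cell data} $\sC(\omega)$ list the outcomes of all $\tau$-events supported in the interior of a cell. We write $Z(\omega)$ for the outcomes of all $\rho$-events in $[-\frac12,\frac32]^2$. By \eqref{eq:reg} and Proposition~\ref{prop:glue}, there is a function $\hat Z$, independent of the mesh, such that
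\begin{equation}\label{eq:predict}
\p[\omega\text{ is regular and }Z(\omega)=\hat Z(\sC(\omega))]\ge1-s^5 .
\end{equation}

\begin{defn}
Let $\omega,\omega'$ have meshes $1/n,1/n'$ and representatives $x_e,x'_e$, and let $V\subset U$ be boxes. We write $\omega\xrightarrow{\lambda,\eps}\omega'$ \emph{from $U$ to $V$} if they have the same occupied ports in $V$ and the following holds. For every $f$ on the open sites of $\omega$ in $U$ there is $g$ on the open sites of $\omega'$ in $V$ with
\[
a_{n'}\|g\|_V\le\lambda\,a_n\|f\|_U,\qquad |g(x_e')-f(x_e)|\le\eps\,a_n\|f\|_U\quad\text{for all occupied }e\subset V.
\]
We say that $\sH(n,n',K,\lambda)$ holds if the two percolations can be coupled so that, with probability at least $1-K^{-10}$, we have $\sC(\omega)=\sC(\omega')$ and $\omega\xrightarrow{\lambda,K^{-1/4}}\omega'$ from $Q_4$ to $Q_3$.
\end{defn}

\begin{prop}\label{prop:start}
For each large $K$, $\sH(n,n',K,1)$ holds for all sufficiently large $n,n'$.
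\end{prop}

\begin{prop}\label{prop:step}
If $K$ is large, $\lambda\in[\frac12,2]$ and $\sH(n,n',K,\lambda)$ holds, then $\sH(Kn,Kn',2K,\lambda')$ holds with
\[
\lambda'=\lambda\,(1+CK^{-1/50})\,\frac{a_{Kn'}/a_{n'}}{a_{Kn}/a_n}.
\]
\end{prop}

\begin{prop}\label{prop:cal}
For every $\eps>0$, if $K$ is large enough then $\sH(n,n',K,\lambda)$ implies $\lambda\ge1-\eps$.
\end{prop}

The proof of Proposition~\ref{prop:step} combines three devices. The Efron--Stein inequality shows that the cell data nearly determine the metric; it is used in a similar way in \cite{GM}. A multiscale argument of the kind introduced in \cite{FS} tolerates one bad region at each scale. Local comparisons are patched together by De Giorgi's averaging over cutoff functions \cite{DM}.

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollaries~\ref{cor:cross} and~\ref{cor:walk}]
Let $\eps\in(0,1/10)$. Put
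\[
K_k=2^kK_0,\qquad M_k=\prod_{j<k}K_j,\qquad\Pi_k=\prod_{j<k}(1+CK_j^{-1/50}).
\]
Take $K_0\ge2^{A_4}$ so large that the three propositions apply and $\Pi_k\le1+\eps$ for all $k$. Let $n,n'$ be large multiples of $K_0^{A_4}$. Then $M_kn$ and $M_kn'$ are multiples of $K_k^{A_4}$. Set
\[
\theta_k=\frac{a_{M_kn'}}{a_{M_kn}}\cdot\frac{a_n}{a_{n'}} .
\]
We claim that $\sH(M_kn,M_kn',K_k,\Pi_k\theta_k)$ and $\sH(M_kn',M_kn,K_k,\Pi_k/\theta_k)$ hold for all $k$. For $k=0$ this is Proposition~\ref{prop:start}. If both hold for $k$, then Proposition~\ref{prop:cal} gives
\begin{equation}\label{eq:theta}
\frac{1-\eps}{1+\eps}\le\theta_k\le\frac{1+\eps}{1-\eps}.
\end{equation}
In particular $\Pi_k\theta_k^{\pm1}\in[\frac12,2]$, and Proposition~\ref{prop:step} gives the claim for $k+1$.

Write $b_n=a_n/n^\gamma$. By (M1), $\theta_k\to b_n/b_{n'}$, so this ratio also satisfies \eqref{eq:theta}. Since $b_{Rn}/b_n\to1$ for $R=K_0^{A_4}$, the divisibility condition can be dropped at the cost of a factor $1+o(1)$. Thus $\log b_n$ is Cauchy, which proves \eqref{eq:main}.

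The counting measure in \cite[Theorem~1.1]{DMMY} is divided by $n^2A_1(n)$, and the jump rate in \cite[Theorem~1.5]{DMMY} is $n^2A_1(n)\q_n^\res$. So the rest of Theorem~\ref{thm:main} and Corollary~\ref{cor:walk} follow from \eqref{eq:main} and Corollary~\ref{cor:arm}. The mean and quantiles of $S_n$ are comparable to $\q_n$ by \cite[Corollary~1.2]{DMMY}, which gives Corollary~\ref{cor:cross}.
\end{proof}

\section{Rate of convergence of the loops}\label{sec:loops}

In this section distances are Euclidean. A boundary point of a lattice domain $\Omega$ is \emph{admissible} if it lies on only one hexagon of $\Omega$. This excludes finitely many points. Throughout, $\phi\colon\Omega\to\HH$ is conformal, $N$ is large, and
\begin{equation}\label{eq:N}
\dist(\phi^{-1}(i),\partial\Omega)\ge N/n .
\end{equation}
By the Beurling and Koebe estimates, the image of each hexagon has spherical diameter at most $CN^{-1/4}$. No constant below depends on $\Omega$.

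\subsection{A uniform Cardy formula}

\begin{lem}\label{lem:cardy}
Take four admissible points whose images are at mutual spherical distance at least $1/100$. Then the crossing probability is within $CN^{-c}$ of the value given by Cardy's formula.
\end{lem}

\begin{proof}
We may move the points to midpoints of their edges. Let $u_1,u_2,u_3$ be three of them in counterclockwise order, and put $\theta=e^{2\pi i/3}$. Let $\Phi$ map $\Omega$ conformally onto the triangle $T$ with vertices $\Phi(u_j)=\theta^j$. For a mid-edge $z$, choose uniformly a set of half-edges consisting of disjoint loops and two paths that pair up $u_1,u_2,u_3,z$. Put $F(z)=\sum_j\theta^j\p[z\text{ is paired with }u_j]$. Khristoforov and Smirnov \cite{KS} prove the following.
\begin{enumerate}
\item[(a)] If $z_1,z_2,z_3$ are the mid-edges around a vertex $v$, then $\sum_k(z_k-v)F(z_k)=0$.
\item[(b)] For $z\in\partial\Omega$, the half-edges are the percolation interfaces with four colour changes. The value $F(z)$ lies on the same side of $T$ as $\Phi(z)$, and its barycentric coordinates are the two crossing probabilities.
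\item[(c)] Adjacent mid-edges at distance $d$ from $\partial\Omega$ satisfy $|F(z)-F(z')|\le C(nd)^{-c}$.
\end{enumerate}
Extend $F$ piecewise constantly to the hexagons, and put $G=F\circ\Phi^{-1}-\mathrm{id}$. We must show that $|G|\le CN^{-c}$ on $\partial T$.

\medskip\textbf{Step 1:} \emph{For $y\ge N^{-c}$, the oscillation of $G$ on any disc of radius $y$ centred on $\partial T$ is at most $Cy^c$.}

The conformal map from $T$ to the unit disc is bi-H\"older, so we may work in the disc. Consider a half-annulus centred on the unit circle whose radii have a large fixed ratio. Let $d_1$ be the infimum of the diameters in $\Omega$ of the curves crossing it, and $d_2$ the infimum for the crosscuts separating its two circles. Test the family of crosscuts with the indicator of a disc of radius $2(d_1+d_2)$ centred on a nearly minimal crossing. As in \cite{KeS}, this bounds the extremal length of the crossings by $C(1+d_1/d_2)^2$. Hence $d_1\ge100d_2$ if the ratio is large. By RSW, or trivially if $d_2<1/n$, there is an open crosscut with probability at least $c$. The same holds for closed crosscuts.

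Now let $z,z'$ be mid-edges in a half-disc of radius $y$, with $z'$ on the boundary. Taking the symmetric difference with a path from $z'$ to $z$ is a bijection between their configurations. The path can be chosen in the half-disc of radius $2y$. Surround this half-disc by a half-annulus of ratio $cy^{-1/2}$ that contains no $u_j$ and surrounds at most one. Except with probability $Cy^c$, the configuration of $z'$ has crosscuts of both colours there. One of them is crossed by interfaces at most once, at an endpoint. By parity the pairing is then forced inside this crosscut, and it is unchanged outside. This proves the claim.

\medskip\textbf{Step 2:} \emph{If $\zeta$ is smooth and supported at distance at least $y$ from $\partial T$, then}
\begin{equation}\label{eq:weak}
\Big|\int_T G\,\bar\partial\zeta\Big|\le Cy^{-C}N^{-c}\|\zeta\|_{C^2}.
\end{equation}
The integral equals $\int_\Omega F\,\bar\partial\varphi$, where $\varphi=(\zeta\circ\Phi)\Phi'$. Multiply (a) by $\varphi(v)$ and sum over $v$. Viewing each edge $e$ as a complex number, we find that $\sum_eF(e)(e^2\partial\varphi+|e|^2\bar\partial\varphi)$ vanishes up to the Taylor remainder. Group the edges at the vertices of one bipartite class. The three numbers $e^2$ at a vertex sum to zero, so (c) controls the first term. The second term is a Riemann sum for a constant multiple of our integral. By Koebe's theorem $\varphi$ is supported at distance at least $cy^CN/n$ from $\partial\Omega$, and \eqref{eq:weak} follows.

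\medskip\textbf{Step 3:} \emph{Reflection.}

Extend $G$ to the plane as a vector field invariant under the reflections in the sides of $T$. It is doubly periodic, and it has mean zero by rotational symmetry. By (b), $G$ is parallel to each side at the boundary mid-edges. So the bound of Step~1 also holds for the extension, on discs centred on the lines of the tiling.

Let $G_h$ be the mollification of $G$ at scale $h\ge y$. To estimate $\bar\partial G_h$ at a point, split the mollifier by a partition of unity at scale $y$. For the pieces away from the lines use \eqref{eq:weak}. For each of the $O(1/y)$ other pieces, subtract a constant from $G$ and use Step~1. This gives
\[
\|\bar\partial G_h\|_\infty\le Ch^{-C}(y^c+y^{-C}N^{-c}).
\]
The Cauchy kernel of the torus is integrable, so the same bound holds for $\|G_h\|_\infty$. Finally, $|G-G_h|\le Ch^c$ on $\partial T$. Take $y$ to be a small power of $1/N$, and $h$ a small power of $y$.
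\end{proof}

\subsection{The driving function}

Suppose that $\phi^{-1}(0)$ and $\phi^{-1}(\infty)$ are admissible. Treat the left boundary arc as open and the right arc as closed. One step of the exploration reveals the hexagon at the current colour change, called the tip, and keeps the unexplored component adjacent to $\phi^{-1}(\infty)$. Let $\cK_j\subset\HH$ be the hull after $j$ steps, $g_j$ its hydrodynamically normalized map, $2t_j$ its half-plane capacity and $W_j$ the image of the tip. Fix $t_*\le10^{-3}$. An \emph{episode} is the exploration run until $t_j\ge t_*$ or $|W_j|\ge1/10$. It \emph{fails} in the second case.

During an episode the remaining domain satisfies \eqref{eq:N} with $cN$ in place of $N$, for the map $g_j\circ\phi-W_j$. Each step removes the region behind a crosscut on the boundary of one hexagon. Growing these crosscuts in turn gives a Loewner chain whose piecewise continuous driving function $\xi$ satisfies $|\xi_t-W_j|\le CN^{-1/4}$ on $[t_j,t_{j+1}]$. In particular the hull stays in the unit disc.

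\begin{lem}\label{lem:drive}
There is a coupling with a standard Brownian motion $B$ such that, with probability at least $1-CN^{-c}$, we have $|\xi_t-\sqrt6B_t|\le N^{-c}$ throughout the episode.
\end{lem}

\begin{proof}
Let $\delta$ be a small power of $1/N$. Divide the episode into blocks, ending a block as soon as $\Delta t\ge\delta^2$ or $|\Delta W|\ge\delta$. At the start of a block, mark the boundary points with images $W-1$ and $W+y$, where $y\in\{1,2\}$, perturbed if necessary to be admissible. Consider the event of an open crossing from $[W-1,W]$ to $[W+y,\infty]$. During the block its conditional probability is a crossing probability in the current domain. By Lemma~\ref{lem:cardy} it equals $\mathsf F(x)+O(\delta^3)$. Here $x\in(0,1)$ is the relative position of $W$ between the images of the marked points, and $\mathsf F'(x)$ is proportional to $(x(1-x))^{-2/3}$. Loewner's equation gives
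\[
\Delta x=\frac{\Delta W}{1+y}+\frac{2\Delta t}{(1+y)^2}\,\frac{1-2x}{x(1-x)}+O(\delta^3).
\]
So, conditionally on the past and with $x=1/(1+y)$,
\[
\frac{\mathsf F'(x)}{1+y}\,\E[\Delta W]+\frac{\mathsf F''(x)}{2(1+y)^2}\,\E[(\Delta W)^2-6\Delta t]=O(\delta^3).
\]
Since $\mathsf F''(1/2)=0\ne\mathsf F''(1/3)$, both expectations are $O(\delta^3)$.

Every block except the last has $\Delta t+(\Delta W)^2\ge\delta^2$, so the expected number of blocks is $O(\delta^{-2})$. Subtract the conditional means from the increments of $W$ to get a martingale $M_k$. It differs from $W$ by $O(\delta)$ in mean, uniformly over the block ends. By Skorokhod embedding, $M_k=\sqrt6B_{\sigma_k}$, where conditionally $6\E[\Delta\sigma]=\E[(\Delta M)^2]$ and $\E[(\Delta\sigma)^2]\le C\delta^4$. The increments of $\sigma-t$ thus have conditional mean $O(\delta^3)$ and variance $O(\delta^4)$. Doob's inequality gives $\E\max|\sigma-t|\le C\delta$. Markov's inequality and the Brownian modulus of continuity now bound the error by $\delta^{1/5}$, except with probability $C\delta^{1/2}$.
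\end{proof}

\subsection{One replacement}

A \emph{state} is a lattice domain whose boundary is monochromatic or has two colour changes at admissible points. In the second case we add to $Y_P$ the homotopy class of the \emph{chord}, the interface joining the colour changes. Let $\nu(\Omega)$ be the law of $Y_{P\cap\Omega}$ for the continuum model in the state $\Omega$.

In the next lemma there are no punctures in $\{|z|\le50\}$. Chord endpoints in this half-disc are joined inside it: to each other if there are two, and to a fixed point if there is one.

\begin{lem}\label{lem:thin}
Consider the continuum model in $\HH$ with closed arc $(W,V)$, where $|W|\le1$ and $V\in[W,5]\cup\{\infty\}$. Let $\cJ$ be the region below the graph of a continuous function that is supported in $[-9,9]$ and bounded by $2h$. Removing $\cJ$, and moving the finite colour changes by $O(h)$, changes the law of $Y_P$ by at most $Ch^c$.
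\end{lem}

\begin{proof}
By (P1) it suffices to treat percolation with a very fine mesh. We modify the domain and its boundary colours in one small box at a time. Suppose that the box contains $k\in\{0,1,2\}$ colour changes, and that at most $2-k$ interface strands cross a half-annulus of radius at most $1$ around it. Then the way in which the strands connect inside is forced, so the modification does not change $Y_P$.

Let $u=h^{1/8}$. If $V-W\le u$, first make the modification in a box of radius $3u$ around $W$. Otherwise make it in boxes of radius $u^2$ around the finite colour changes. By RSW, except with probability $Cu^c$ there is an open half-circuit around each such box, and this gives the required bound on the strands.

Now remove the rest of $\cJ$ in columns of width $h$. A removal matters only if four strands cross the rectangular half-annulus of radii $Ch$ and $u^2/4$ around the column. There are three arms between these strands. They use no removed sites, since removed sites are attached vertically to the boundary. By \eqref{eq:arms} the total probability is at most $Ch^{-1}(h/u^2)^{19/10}\le Ch^{2/5}$.
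\end{proof}

Let $\Omega$ be a state in which $|\phi|\ge100$ at every puncture. If there are colour changes, assume that $\phi$ sends them to $0$ and $\infty$. By colour symmetry assume that the left arc is open. Run an episode, and let $\Omega'$ be the remaining domain with its true boundary colours. The revealed hexagons form a connected set, so $\Omega'$ is a state. If $\Omega$ is monochromatic, the closed arc of $\Omega'$ is the right side of the hull. The hull lies in a half-disc without punctures. Hence $Y_P$ in $\Omega$ is obtained from $Y_P$ in $\Omega'$ by completing the chord in this half-disc. Call this map $\Theta$.

\begin{lem}\label{lem:episode}
The probability that the episode fails, and the total variation distance between $\nu(\Omega)$ and $\E[\Theta_*\nu(\Omega')]$, are both at most $CN^{-c}+C\exp(-c/t_*)$.
\end{lem}

\begin{proof}
The first bound follows from Lemma~\ref{lem:drive}. Let $\cK,g$ be the final hull and map of the episode. Let $\tilde\cK,\tilde g$ be those of the $\SLE_6$ driven by $\tilde\xi=\sqrt6B$, at time $t_*$. By the Markov property in (P1), it suffices to compare the continuum models outside $\cK$ and outside $\tilde\cK$. We may assume that the episode does not fail and that $|\xi-\tilde\xi|\le\kappa$, where $\kappa=N^{-c}$ and $c<1/4$.

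Let $V_t$ be the right endpoint of the image of the hull at time $t$. It satisfies $V\ge\xi$ and $dV\ge2\,dt/(V-\xi)$, with equality while $V-\xi\ge\kappa$, and its jumps are at most $\kappa$. The same holds for $\tilde V$. So $|V-\tilde V|$ cannot increase while it exceeds $3\kappa$, and it stays below $4\kappa$.

For $y=\im z\in[\kappa,1]$, the reverse Loewner flow gives $|g^{-1}(z)-\tilde g^{-1}(z)|\le C\kappa/y$ and $|(\tilde g^{-1})'(z)|\ge cy$; see \cite{JRW}. The overshoot $O(N^{-1/2})$ of the time $t_*$ is absorbed in the first bound. Put $h=\kappa^{1/4}$ and $\psi=\tilde g\circ g^{-1}$. By Koebe's theorem, $\psi$ is defined and within $Ch^2$ of the identity on $\{\im z\ge h/2\}$. By Gronwall's inequality and reflection, the same is true on $\{|z|\ge6\}$.

Let $\cJ=\{x+iy:0\le y\le\min(h,8-|x|)\}$. Cauchy's estimate gives $|\psi'-1|\le Ch$ on the upper boundary of $\cJ$. So $\psi$ maps $\HH\setminus\cJ$ onto $\HH\setminus\tilde\cJ$, where $\tilde\cJ$ is also as in Lemma~\ref{lem:thin}. Starting from the model outside $\cK$, apply $g$, remove $\cJ$, apply $\psi$, restore $\tilde\cJ$ and apply $\tilde g^{-1}$. The punctures return to their places, and the colour changes need to be moved by only $O(h)$. Conformal invariance and two uses of Lemma~\ref{lem:thin} finish the proof.
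\end{proof}

\subsection{Proof of Theorem~\ref{thm:loops}}

Let $k=|P|\le C\delta^{-2}$, and let $\sigma\ll\rho\ll\delta$ be chosen below. We maintain a family of disjoint states, starting from $\Omega$. A state is \emph{active} if it contains at least two punctures, or if it has a chord and at least one puncture. In the other states $Y_P$ is trivial. We apply the operations below to active states until none is left. We \emph{abort} if an episode fails, or if a puncture of an active state is within $2\rho$ of its boundary.

\medskip\textbf{Step 1:} \emph{The operations.}

For a state with a chord, let $\phi$ send the colour changes to $0$ and $\infty$, scaled so that the minimum of $|\phi|$ over the punctures is $100$. For a monochromatic state, first map one puncture to $i$ and an admissible point to $\infty$. Pick the image of an admissible point in $[-1,1]$ at distance at least $1/(4k)$ from the images of all punctures. Translate it to $0$ and scale as before. Put $o=\phi^{-1}(i)$, and let $d$ be its distance to the boundary of the state. In the monochromatic case Koebe's theorem gives $d\ge c\rho k^{-2}$, and we will take $\sigma$ smaller than this.

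If $d\ge\sigma$, run an episode with $t_*=\rho$.

If $d<\sigma$, then the state has a chord, and there is no puncture within $\rho$ of $o$. Let $z$ be a puncture with $|\phi(z)|=100$. For a large constant $C_1$, some arc $\chi$ of the circle of radius $C_1\sigma$ around $o$ is a crosscut separating $z$ from $o$. Let $\Omega^*$ be the side of $\chi$ containing $z$. By Beurling's estimate $\phi(\Omega^*)$ has small spherical diameter, so it stays away from $0$ and $\infty$. Thus the boundary arc of $\Omega^*$ has a single colour, say open. \emph{Paint} open all hexagons of $\Omega^*$ that meet the circle of radius $\sqrt{\sigma\rho}$ around $o$. The state splits into smaller states, and the one containing $z$ is monochromatic.

Extend the percolation in the state by independent sites. Except with probability $C(\sigma/\rho)^c$, there is an open circuit between radii $2C_1\sigma$ and $\sqrt{\sigma\rho}/2$, and another between $2\sqrt{\sigma\rho}$ and $\rho$. We then call the painting \emph{harmless}. In this case every interface touching a painted hexagon, before or after painting, is trapped between the circuits and the open boundary arc. So only loops of diameter at most $2\rho$ that surround no puncture are altered. Applying this to percolation with a finer mesh and using (P1), we see that painting also changes the continuum law of $Y_P$ by at most $C(\sigma/\rho)^c$.

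\medskip\textbf{Step 2:} \emph{The number of operations.}

An episode that does not fail lowers the logarithm of the conformal radius by at least $c\rho$ at each point of $\phi^{-1}(\{|z-i|<1/2\})$. This set has area at least $cd^2$, and the conformal radius there remains at least $cd$. Consider the integral of $\log_+(\text{conformal radius}/cd_0)$ over all states. It starts below $C\log(1/d_0)$ and never increases. Hence there are at most $C\rho^{-1}d_0^{-3}$ episodes with $d\ge d_0$.

So there are at most $C\rho^{-1}\sigma^{-3}$ episodes, of which at most $Ck^6\rho^{-4}$ start in monochromatic states. Each painting creates a monochromatic state containing a puncture. Such a state is either inactive or is next treated by an episode. Thus there are at most $Ck^6\rho^{-4}$ paintings.

\medskip\textbf{Step 3:} \emph{The boundary stays away from the punctures.}

Except with probability $Ck(\rho/\delta)^c$, each puncture $z$ is surrounded by two nested interface loops at distances between $10\rho$ and $\delta/2$. Harmless paintings preserve these loops. Suppose that $z$ lies in an active state, and let $\Omega^0$ be its most recent monochromatic ancestor, possibly the state itself. Then $\Omega^0$ contains another puncture, so the cluster $\cC$ along $\partial\Omega^0$ lies outside the outer loop. In each later state containing $z$, the boundary arc with the colour of $\cC$ overlaps the corresponding arc of the previous state. It therefore belongs to $\cC$. The other arc belongs to a cluster adjacent to $\cC$. Both arcs thus lie outside the inner loop, and $z$ does not cause an abort.

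\medskip\textbf{Step 4:} \emph{Summing the errors.}

After $j$ operations, $Y_P$ for the painted configuration is a known function of its values in the active states, and the percolation in those states is still unbiased. Let $\nu_j$ be the law obtained by using independent continuum models in them instead. Then $\nu_0=\nu(\Omega)$. If we never abort and all paintings are harmless, the last $\nu_j$ is the point mass at the percolation value of $Y_P$. Lemma~\ref{lem:episode} and Step~1 bound the distance between $\nu_j$ and the conditional expectation of $\nu_{j+1}$. So the distance in the theorem is at most
\[
Ck(\rho/\delta)^c+Ck^6\rho^{-4}(\sigma/\rho)^c+C\rho^{-1}\sigma^{-3}\big((n\sigma)^{-c}+\exp(-c/\rho)\big).
\]
Take $\rho$ to be a large power of $\delta$, and $\sigma$ a large power of $\rho$. The bound is then $C\delta$ whenever $n\ge\delta^{-C_2}$, for some constant $C_2$. For such $n$ we may replace $\delta$ by the smaller number $n^{-1/C_2}$. For other $n$ the theorem is trivial with $c=1/C_2$. \qed

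\section{Connection events}\label{sec:conn}

\subsection{From loops to connections}

\begin{lem}\label{lem:decode}
Let $E=\{A\lr A'\text{ in }U\}$ be a $\rho$-event and let $r\le\rho/1000$ be dyadic. Let $P$ consist of the points of a generic translate of $r^{20}\Z^2$ in a box containing $U^{+\rho/2}$. Fix a boundary colour. There is a set $\mathcal Y$ such that $\p[E\triangle\{Y_P\in\mathcal Y\}]\le C\rho^{-C}r^c$ for every $n\ge r^{-21}$ and every lattice domain containing the box.
\end{lem}

\begin{proof}
All grids in this proof are translated along with $P$. Call a configuration \emph{good} if, in $U^{+\rho/4}$, it is $(r^{20},r)$-regular and has the following property. Every open crossing of an $r\times3r$ grid rectangle, between its long sides, is connected within distance $4r$ to an open circuit of diameter at most $r$ that surrounds a puncture.

To estimate the probability of this property, take the crossings to be horizontal. Every crossing meets one of the successive lowest crossings, whose expected number is bounded. Given one of these, the sites above it are unbiased. In each of $cr^{-19}$ disjoint vertical strips, RSW attaches a suitable circuit to it from above with probability at least $c$. With \eqref{eq:reg}, this shows that a configuration is good with probability at least $1-Cr$.

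We claim that if $\omega,\omega'$ are good, $Y_P(\omega)=Y_P(\omega')$ and $\omega\in E$, then $\omega'\in E^{+20r}$. Given the claim, let $\mathcal Y$ be the set of values of $Y_P$ on good configurations in $E$, over all meshes and domains. Lemma~\ref{lem:stab} then completes the proof.

To prove the claim, take an open path realizing $E$, and attach a circuit near each end. Let $\ell$ be the closed curve that goes around the first circuit, along the path, around the second circuit and back. It winds around two punctures, so every interface loop surrounding it is recorded in $Y_P$. The recorded loops of $\omega$ and $\omega'$ are homotopic families of disjoint simple loops. They are therefore related by an ambient isotopy of $\R^2\setminus P$ \cite[Section~1.2]{FM}. Apply this isotopy to $\ell$. Each unrecorded loop of $\omega'$ bounds a disc with at most one puncture, so we can push the image off these discs. The colour of a point is determined by the parity of the number of loops surrounding it. We thus obtain an $\omega'$-open curve $\ell'$ that is freely homotopic to $\ell$.

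The grid lines through $P$ cut the universal cover of $\R^2\setminus P$ into faces, which form a tree. Corresponding lifts of $\ell$ and $\ell'$ have the same axis in this tree, and both visit every face of the axis. The axis projects into $U^{+10r}$. Its projection has the same winding numbers as $\ell$, so it meets both $A^{+10r}$ and $A'^{+10r}$. Let $\mathcal T$ be the subtree of faces that can be reached from the axis without crossing a port. Whenever the lift of $\ell'$ leaves $\mathcal T$, it does so through a port and returns through the same port. By regularity, the points of exit and return are joined by an open path within distance $r$ of that port. Making these shortcuts gives a path realizing $E^{+20r}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tv}]
Take a lattice domain of mesh $1/n$ containing a neighbourhood of all the events. By Theorem~\ref{thm:loops} and (P1), the laws of $Y_P$ at meshes $1/n$ and $1/n''$ are within $Cr^{-20}n^{-c}$ for all large $n''$. Apply Lemma~\ref{lem:decode} to each of the $C\rho^{-C}$ events, with $r$ a small power of $1/n$. If $r>\rho/1000$ there is nothing to prove. This gives the result for the pair $n,n''$. Do the same for $n',n''$ and use the triangle inequality.
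\end{proof}

\subsection{Gluing}\label{sec:glue}

\begin{proof}[Proof of Proposition~\ref{prop:glue}]
It suffices to use events of resolution $\tau/C_0$ for a dyadic constant $C_0$, and then to rename $\tau$. Let $\cL$ be the union of the lines of the grid $\rho\Z^2$. Let $t\asymp\tau^{1/22}$ be dyadic. We may assume that $t\le\rho/10$ and that $\tau/t$ is small. By Lemma~\ref{lem:stab} we may replace $E$ by $E^{+t}$, whose sets we again call $A,A',U$. For $x\in\cL$, their sides meet $B(x,t/2)$ along at most one line.

\medskip\textbf{Step 1:} \emph{Local predictions.}

Let $\delta>0$ be a small constant chosen in Step~3, and let $\eps$ be dyadic and small in terms of $\delta$. Cut the lines of the grid $\tau\Z^2$ in $U$ into segments of length $\eps\tau$, called \emph{nodes}. For $x\in\cL\cap\tau\Z^2$ put $b_x=B(x,200\tau)$. Consider the events that two nodes at distance at least $2\tau$ are connected in $U\cap b_x$. Up to translation and scaling by $\tau$, there are finitely many such events and finitely many positions of $\cL$ near $b_x$.

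By Lemma~\ref{lem:decode} and (P2), each of these events can be predicted with arbitrarily small error from the crossings of finitely many dyadic polygonal quads in $B(x,300\tau)\setminus\cL$, once $n\tau$ is large. Choose $\mathsf m\ge9$ and $C_0$ so that these crossings are $(\tau/C_0)$-events and $n\tau\ge C_0$ suffices.

Call $x$ \emph{defective} if one of its predictions is wrong, or if some node $v\subset b_x$ has two open paths in $U$ to distance $\tau$ that are not connected in $U\cap v^{+\tau}$. By \eqref{eq:arms}, the second possibility has probability at most $C\eps^{1/5}$. So we can arrange that $\p[x\text{ is defective}]\le\delta$. This event depends only on $B(x,300\tau)$.

\medskip\textbf{Step 2:} \emph{The global prediction.}

The \emph{core} of a $\rho$-square is its set of points at distance at least $\tau$ from $\cL$. Two nodes at distance at least $2\tau$ are \emph{linked} if they are connected in the intersection of $U$ with a core, or are predicted to be connected in some $U\cap b_x$. Let $\hat E$ be the event that a chain of links joins a node contained in $A$ to a node contained in $A'$, with all intermediate nodes within $50\tau$ of $\cL$.

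Obtain $\omega^+$ and $\omega^-$ from $\omega$ by opening, respectively closing, all boxes $b_x$ with $x$ defective. If $\hat E$ holds, then $\omega^+\in E$. Indeed, false links and nodes at which consecutive paths do not join up lie in defective boxes.

Conversely, suppose that $\omega^-\in E$. Take an open path from a node in $A$ to a node $v_*$ in $A'$. From the current node, follow the path to the first node that is within $50\tau$ of $\cL$ and at distance at least $2\tau$ from both the current node and $v_*$. If there is none, follow it to $v_*$. A piece that leaves a core at a point $y$ stays in $B(y,40\tau)$, since otherwise it would have met an eligible node earlier. It thus lies in a box $b_x$, and $x$ is not defective because the path is open in $\omega^-$. So $\hat E$ holds.

It follows that, on $E\triangle\hat E$, opening or closing the boxes of some set $S$ of defective points changes the outcome of $E$. Take $S$ minimal, so that each of its boxes is pivotal. Consider an annulus of radii $r_1<r_2\le t/2$ centred in $S$ that meets none of these boxes. In $\omega$ it has four alternating arms up to the nearest side of $A$, $A'$ or $U$, and three half-plane arms beyond that distance. This arm event has probability at most $C(r_1/r_2)^{6/5}$.

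\medskip\textbf{Step 3:} \emph{Summing over the defects.}

Put $u=1000\tau$, let $L$ be a large constant, and let $k_*$ be maximal with $uL^{k_*}\le t$. Set $S_{-1}=S$. For $0\le k\le k_*$, let $S_k$ be a maximal $uL^k$-separated subset of $S_{k-1}$. Each box $B(y,300\tau)$ with $y\in S$ lies within $2uL^k$ of a point of $S_k$. For $x\in S_0$, let $\lev(x)$ be the last $k$ with $x\in S_k$.

Suppose that $x\in S_{k+1}$ has no other point of $S_k$ at distance less than $uL^{k+1}$. Then the annulus around $x$ of radii $3uL^k$ and $uL^{k+1}/3$ avoids all these boxes. Its arm event has probability at most $L^{-1.1}$ if $L$ is large. These annuli are disjoint: this is clear for equal $k$, and the points of such an annulus have distance to $S$ in $[uL^k,uL^{k+1}/3]$. Each point of $S_k\setminus S_{k+1}$ disqualifies at most $9$ points of $S_{k+1}$. So there are at least $\sum_{x\in S_0}(\lev(x)-9)$ annuli. By independence, a given sequence $(S_k)_{k\ge0}$ arises with probability at most
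\[
\prod_{x\in S_0}\delta L^{10}L^{-1.1\lev(x)} .
\]

Give each point of level $k<k_*$ a parent in $S_{k+1}$ within distance $uL^{k+1}$. This makes $S_0$ a forest rooted at $S_{k_*}$. Given its parent, a point of level $k$ has at most $CL^{k+1}$ possible positions on $\cL$. Choose $\delta$ so that $C\delta L^{11}\sum_kL^{-k/10}\le1/8$. There are at most $4^j$ plane trees with $j$ edges, and at most $C(\rho\tau)^{-1}$ positions for a root. Hence the total weight of all trees is at most
\[
C(\rho\tau)^{-1}(\tau/t)^{1.1}\le C\rho^{-1}\tau^{1/20}.
\]
If this is at most $1/2$, the total weight of all nonempty forests is at most twice as large. Otherwise the proposition is trivial.
\end{proof}

\subsection{The one-arm probability}

\begin{proof}[Proof of Corollary~\ref{cor:arm}]
We follow the ratio method of \cite{DGLZ}, using the coupling of \cite{Kes,GPS}. Fix an integer $R\ge2$ and put $u_n=A_1(Rn)/A_1(n)$. At mesh $1/n$, consider percolation conditioned on an arm from $B(0,1/n)$ to $\partial B(0,1)$, and percolation conditioned on an arm from $B(0,\rho)$ to $\partial B(0,1)$. By the Harris inequality we can reveal both site by site so that they dominate the same unconditioned percolation. Reveal outwards until we find the innermost open circuit of the latter around $B(0,\rho)$. It lies in $B(0,1)$ except with probability $C\rho^c$, and outside it the two conditional laws agree. Thus
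\[
u_n=\frac{\p[B(0,\rho)\lr\partial B(0,R)]}{\p[B(0,\rho)\lr\partial B(0,1)]}+O(\rho^c).
\]
The denominator is at least $c\rho^C$. Proposition~\ref{prop:tv}, with $\rho$ a small power of $1/n$, gives $|u_n-u_{n'}|\le C_Rn^{-c}$ for all $n'\ge n$. Since $A_1(n)=n^{-5/48+o(1)}$ by \cite{LSW02}, the limit of $u_n$ is $R^{-5/48}$.

So $v_n=n^{5/48}A_1(n)$ satisfies $v_{Rn}/v_n=1+O_R(n^{-c})$. Taking $R=2$, we see that $v_{2^jn}$ converges to a positive limit $l_n$, and that $v_n=l_n(1+O(n^{-c}))$. Taking $R=n$ gives $v_{n2^j}/v_{2^j}\to1$, so $l_n=l_1$.
\end{proof}

\section{The cell data nearly determine the metric}\label{sec:resample}

\subsection{A priori estimates}

A half-open box $b$ with $m$ sites on each side is \emph{$J$-tame} if:
\begin{enumerate}
\item[(i)] at most $J$ open clusters of $3b$ meet both $b$ and the boundary of $3b$;
\item[(ii)] any two sites joined by an open path in $3b$ satisfy $\varrho_{9b}\le Ja_m$;
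\item[(iii)] there is a function $\chi$ with values in $[0,1]$, equal to $1$ on $b$ and to $0$ outside $2b$, such that $\|\chi\|_{3b}\le J/a_m$.
\end{enumerate}

\begin{lem}\label{lem:tame}
If $J$ is dyadic and divides $m$, then $\p[b\text{ is not $J$-tame}]\le C_\alpha J^{-\alpha}$ for every $\alpha$.
\end{lem}

\begin{proof}
The BK inequality handles (i), and (M1) and (M2) handle (ii).

We first show that (iii) holds with probability close to $1$ for a large constant $J$ and all large $m$. By BK and Menger's theorem, with high probability there are sets $S\subset\frac54b\setminus b$ and $S'\subset2b\setminus\frac74b$ of bounded size that meet all open crossings of these annuli. By (M3), with high probability $\varrho_{3b}(x,y)\ge ca_m$ for all $x\in S$ and $y\in S'$. Choose $f_{xy}$ with values in $[0,1]$, equal to $1$ at $x$ and to $0$ at $y$, with seminorm at most $1/(ca_m)$. The function $\max_x\min_yf_{xy}$ is $1$ on $S$ and $0$ on $S'$. Redefine it to be $1$ on the sites reachable from $b$ without passing $S$, and $0$ on those reachable from outside $2b$ without passing $S'$. This gives $\chi$.

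For large $J$, tile by boxes $b'$ with $m/L$ sites on each side, where $L\asymp J^{1/6}$ is dyadic. Call $b'$ good if it has a cutoff function with the constant just found. These events have finite range of dependence. By a Peierls argument, except with probability $C\exp(-cL)$ no chain of touching bad boxes joins $b$ to $\partial(\frac32b)$. Let $\chi=1$ on $b$ and on the bad boxes chained to it. Elsewhere let $\chi$ be the maximum of the cutoffs of the good boxes that touch this set. By \eqref{eq:potter}, $\|\chi\|_{3b}\le CL^2/a_{m/L}\le CL^5/a_m\le J/a_m$.
\end{proof}

Below, side lengths $\ell$ and parameters $J$ are comparable to fixed powers of $K$, rounded to dyadic numbers. A configuration is \emph{$J$-tame at scale $\ell$} if all boxes of side $\ell$ with corners in $\frac\ell{16}\Z^2\cap[-1,2]^2$ are $J$-tame. By Lemma~\ref{lem:tame}, this fails with probability smaller than any power of $1/K$.

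\begin{lem}\label{lem:flat}
Let $b$ be $J$-tame, and let $f$ be a function on the open sites of a box $U\supset9b$. There is a function $\tilde f$ whose increment along each edge is at most that of $f$ in absolute value, such that
\[
\|\tilde f\|_b=0\qquad\text{and}\qquad\sup|\tilde f-f|\le2J^2a_m\|f\|_{9b}.
\]
\end{lem}

\begin{proof}
On each open cluster of $3b$, the values of $f$ span an interval of length at most $Ja_m\|f\|_{9b}$. Let $I$ be the union of these intervals over the clusters counted in (i), and put $\psi(t)=\int_0^t\mathbf 1_{\R\setminus I}$. Then $\psi\circ f$ is constant on each of these clusters, and it is within $J^2a_m\|f\|_{9b}$ of $f$. Any other cluster of $3b$ that meets $b$ is an entire cluster of $U$. On it, replace $\psi\circ f$ by one of its values.
\end{proof}

\begin{lem}\label{lem:port}
In a regular configuration, an open site is joined within distance $40r$ to a representative if its cluster has diameter at least $30r$ or contains a representative.

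If $\omega,\omega'$ are regular and have the same $\rho$-events, then they have the same occupied ports. Moreover, if $x_e\lr x_{e'}$ in a box $V$, then $x'_e\lr x'_{e'}$ in $V^{+20r}$.
\end{lem}

\begin{proof}
A cluster of diameter at least $30r$ leaves the $r$-square of the given site through an occupied port, and regularity applies there. For smaller clusters the first claim is trivial.

Being occupied is a $\rho$-event. If $\dist(e,e')\ge2r$, then $e\lr e'$ in $\omega'$, inside a grid box slightly larger than $V$. Regularity attaches this path to $x'_e$ and $x'_{e'}$. Otherwise, the arm from $x_e$ meets a port $e''$ at distance between $5r$ and $8r$ from $e$. The connections $e\lr e''$ and $e'\lr e''$ hold in $V^{+12r}$ for both configurations. Regularity at the three ports joins them up.
\end{proof}

\begin{lem}\label{lem:dual}
Let $\omega,\omega'$ have the same occupied ports in $V\subset U$, and let $\eps\le1$. Write $d=\q_n^{-1}D_U$ for $\omega$ and $d'=\q_{n'}^{-1}D_U$ for $\omega'$. Suppose that, for all occupied $e,e'\subset V$, the distances $d(x_e,x_{e'})$ and $d'(x'_e,x'_{e'})$ are both infinite or differ by at most $\eps^2$. Then $\omega\xrightarrow{1,\eps}\omega'$ from $U$ to $V$.
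\end{lem}

\begin{proof}
For the chemical distance take $g(y)=\min_e\big(f(x_e)+a_n\|f\|_U\,d'(y,x'_e)\big)$, where the minimum is over representatives connected to $y$. If there are none, put $g(y)=0$.

For the resistance, consider the closed convex set $\{(f(x_e))_e:a_n\|f\|_U\le1\}$ and its analogue for $\omega'$. At a vector $(v_e)$ that sums to zero on each cluster, the support function of the first set is
\[
\Big(-\frac12\sum_{e,e'}v_ev_{e'}\,d(x_e,x_{e'})\Big)^{1/2},
\]
where the sum is over connected pairs. At other vectors both support functions are infinite. So the first support function exceeds the second by at most $\eps\sum|v_e|$. By the separation theorem, the first set lies within $\eps$ of the second in the maximum norm. Functions of seminorm zero transfer exactly, since the ports are grouped into clusters in the same way.
\end{proof}

\subsection{Resampling}

\begin{lem}\label{lem:es}
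Let $\omega,\tilde\omega$ be conditionally independent copies given the cell data, and let $j\in\{2,4\}$. With probability at least $1-K^{-20}$, we have $\omega\xrightarrow{1,1/K}\tilde\omega$ from $Q_{j+1}$ to $Q_j$.
\end{lem}

\begin{proof}
Put $U=Q_{j+1}$ and $V=Q_j$. Let $\hat\omega$ equal $\tilde\omega$ on $Q_{j+1/2}$ and $\omega$ elsewhere. It suffices to prove the claim for $\hat\omega$. Let $\cG$ be generated by the cell data and the sites outside $Q_{j+1/2}$. Given $\cG$, the cells in $Q_{j+1/2}$ are independent, and $\omega,\hat\omega$ are independent copies. Call a configuration \emph{typical} if it satisfies the event in \eqref{eq:predict}.

\medskip\textbf{Step 1:} \emph{A crude bound.}

Let $U^-$ be $U$ with a boundary strip of width $t=K^{-40}$ removed. Suppose that two sites of $V$ are connected in $U$ but not in $U^-$. Then a closed path separates them in $U^-$, and a simple open path passes around one of its ends. This gives three half-plane arms from a box of side $Ct$ to distance $w/2$. By \eqref{eq:arms}, the probability of this is at most $K^{-30}$.

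Exclude this event for $\omega$ and $\hat\omega$, and suppose that both are typical and $K$-tame at scale $t/16$. By Lemma~\ref{lem:port}, the same pairs of representatives in $V$ are connected in $U$. A path in $U^-$ can be shortened to use each local cluster at scale $t/16$ once. So all finite values of $\varrho_U/a_n$ between these representatives are less than $T=K^{90}$.

\medskip\textbf{Step 2:} \emph{The variance for one pair of ports.}

Fix ports $e,e'\subset V$. Let $F=\min(T,\varrho_U(x_e,x_{e'})/a_n)$, with $F=T$ if either port is unoccupied. Let $\omega^b$ be $\omega$ with the cell $b$ resampled given $\cG$, and let $F^b$ be the corresponding value. Suppose that both configurations are typical, that both ports are occupied, and that $\omega$ is $J$-tame at scale $8s$. Here $J\asymp s^{-\zeta}$ for a small constant $\zeta$.

Choose $f$, depending only on $\omega$, with $a_n\|f\|_U\le1$ and $f(x_e)-f(x_{e'})=F$. Apply Lemma~\ref{lem:flat} in $8b$ to get $\tilde f$. Let $\cC$ be an open cluster of $\omega^b$ in $5b$. We claim that the following numbers all coincide:
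\begin{itemize}
\item $\tilde f(y)$, for $y\in\cC\setminus4b$;
\item $\tilde f(x_{e''})$, for ports $e''$ whose representative in $\omega^b$ lies in $\cC$.
\end{itemize}
If $\cC$ misses $2b$, it is also a cluster of $\omega$ with the same representatives, and the claim is clear. Otherwise, each such $y$ is joined within distance $40r$ to a representative, by a path common to both configurations. By Lemma~\ref{lem:port}, the representatives in $\omega$ of all the ports involved are connected in $8b$. This proves the claim.

Let $g$ take this common value on $\cC$, or the value $0$ if there is none, and let $g=\tilde f$ outside $5b$. Then $\|g\|_U\le\|f\|_U$, and $g$ agrees with $\tilde f$ at corresponding representatives. Hence
\[
(F-F^b)_+\le4J^2a_{8sn}\|f\|_{72b}.
\]
The sum $\sum_b(a_n\|f\|_{72b})^2$ is at most $C$ when $p=2$, and at most $Cs^{-2}$ when $p=\infty$. In the second case $\gamma>1$. So in both cases \eqref{eq:potter} gives $\sum_b(F-F^b)_+^2\le Cs^c$ if $\zeta$ is small, where $c$ does not depend on $A_1$. The exceptional events contribute at most $Cs^{-2}T^2s^5$ to the expectation of this sum. By the Efron--Stein inequality,
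\begin{equation}\label{eq:var}
\E\Big[\max_{e,e'}\operatorname{Var}(F\mid\cG)\Big]\le CT^2s^c .
\end{equation}
The maximum is allowed because the exceptional events do not depend on $e,e'$.

\medskip\textbf{Step 3:} \emph{All pairs of ports.}

Put $u=K^{-1000}$. Among configurations with the given cell data, choose $\cG$-measurably one that is typical and $K$-tame at scale $u$. One exists whenever $\omega$ has these properties. For each square $b$ of the grid $u\Z^2$ and each cluster of $3b$ counted in (i), select one port in $V$ whose representative lies in $b$ and in that cluster, if there is one. At most $K^{2002}$ ports are selected. By \eqref{eq:var} and the choice of $A_1$, with probability at least $1-K^{-30}$ we have $|F(\omega)-F(\hat\omega)|\le K^{-300}$ for all selected pairs.

By Lemma~\ref{lem:port}, each occupied port in $V$ has one of the following properties in both $\omega$ and $\hat\omega$. Either its representative is joined within distance $4u$ to that of a fixed selected port, or its whole cluster has diameter at most $4u$. Suppose that both configurations are $K$-tame at scale $16u$. By \eqref{eq:potter}, such short connections have $\varrho_U\le K^{-300}a_n$. So all finite values of $\varrho_U/a_n$ between representatives in $V$ agree up to $5K^{-300}$. As they are less than $T$, their squares agree up to $K^{-2}$. Lemma~\ref{lem:dual} completes the proof.
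\end{proof}

The next lemma replaces the coupling in $\sH$ by one event for each configuration. This is what allows us to use $\sH$ in many overlapping boxes at once.

\begin{lem}\label{lem:events}
Suppose that $\sH(n,n',K,\lambda)$ holds with $\lambda\le2$. There are events $G,G'$ for the two meshes, depending on $[-1,2]^2$ and of probability at least $1-2K^{-10}$, with the following property. If $\omega\in G$, $\omega'\in G'$ and $\sC(\omega)=\sC(\omega')$, then $\omega\xrightarrow{\lambda,2K^{-1/4}}\omega'$ from $Q_5$ to $Q_2$.
\end{lem}

\begin{proof}
For each value $z$ of the cell data, consider the pairs $(\omega_z,\omega'_z)$ that have data $z$ and satisfy the comparison in $\sH$. If there are any, choose one that minimizes
\[
\p\big[\text{not }\omega\xrightarrow{1,1/K}\omega_z\text{ from }Q_5\text{ to }Q_4\bigm|\sC(\omega)=z\big]
+\p\big[\text{not }\omega'_z\xrightarrow{1,1/K}\omega'\text{ from }Q_3\text{ to }Q_2\bigm|\sC(\omega')=z\big].
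\]
Let $G$ be the event that the pair exists for $z=\sC(\omega)$ and that the first comparison holds. Define $G'$ in the same way from the second comparison. When the coupling in $\sH$ succeeds, it supplies a candidate pair. By Lemma~\ref{lem:es}, the displayed sum for this candidate has mean at most $2K^{-20}$. So $G$ and $G'$ each fail with probability at most $K^{-10}+2K^{-20}$. Composing the three comparisons gives the factor $\lambda$ and an error of at most $K^{-1}+K^{-1/4}+\lambda K^{-1}$.
\end{proof}

\section{Comparison across scales}\label{sec:boot}

\subsection{The initial scale}

\begin{proof}[Proof of Proposition~\ref{prop:start}]
Fix $K$ and put $U=Q_4$, which is a union of cells. It has $(1+8w)n$ sites on each side, and $\q_{(1+8w)n}/\q_n\to(1+8w)^\beta$ by (M1). So by (M3), the open clusters of $U$ with the metric $\q_n^{-1}D_U$ converge jointly with the loops.

Let $\eps>0$ and let $P$ be a fine grid of punctures. For large $n,n'$ we can therefore couple $\omega,\omega'$ in $U$ so that the following holds with probability at least $1-\eps$. The values of $Y_P$ agree. Each open site of $\omega$ in a cluster of diameter at least $r$ has an open partner in $\omega'$ within distance $\eps$. Passing to partners preserves connectedness and disconnectedness in $U$, and changes normalized distances by at most $\eps$.

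By Lemma~\ref{lem:decode}, the cell data in $U$ then agree with probability as close to $1$ as we wish. Couple the sites outside $U$ independently, using Proposition~\ref{prop:tv}. By \eqref{eq:predict}, we may also assume that both configurations are regular and have the same $Z$.

Take $\eps<\rho$. The partner of $x_e$ lies in $e^{+\rho}$ and in a cluster of diameter at least $9r$. So it is joined to $x'_e$ in $e^{+r}$. If $\omega'$ is $K$-tame at scale $4r$, its normalized distance to $x'_e$ is at most $K^{-1}$. Lemma~\ref{lem:dual} now gives $\omega\xrightarrow{1,K^{-1/4}}\omega'$ from $Q_4$ to $Q_3$. All the exceptional events together have probability less than $K^{-10}$.
\end{proof}

\subsection{Bootstrapping}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
We work with meshes $1/(Kn)$ and $1/(Kn')$. Let $U$ and $V$ be the boxes $Q_4$ and $Q_{7/2}$ of level $2K$. The letters $w,r,\rho,\tau$ refer to level $K$. \emph{Fine} ports are those with parameters $(\rho/K,r/K)$. Each port of level $2K$ is a union of fine ports.

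\medskip\textbf{Step 1:} \emph{The good event.}

By Proposition~\ref{prop:tv} and the choice of $A_4$, we can couple $\omega,\omega'$ so that all $(\tau/K)$-events in $[-1,2]^2$ agree with probability at least $1-K^{-20}$. In particular the cell data of level $2K$ then agree.

For each shift $t\in16w\Z\cap[0,1)$, consider the boxes
\[
Q^i_j=K^{-1}\big(i+(t,t)+Q_j\big),\qquad i\in\Z^2,
\]
where $Q_j$ is the box of level $K$. The boxes $Q_0^i$ tile the plane, and we keep those that meet $V$. Over all shifts there are at most $K^3$ tiles. A tile is \emph{bad for $\omega$} if the translated and rescaled configuration is not in the event $G$ of Lemma~\ref{lem:events}. Define bad tiles for $\omega'$ using $G'$.

The probability that two tiles with disjoint regions of dependence are both bad for $\omega$ is at most $4K^6K^{-20}$, and likewise for $\omega'$. Outside these events, there are two boxes $b_1,b_2$ of side $16/K$ such that each bad tile has $Q_5^i$ inside one of them.

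We also require both configurations to be regular for the fine ports and at level $2K$. Finally, we require them to be $K^{1/100}$-tame at the scales $16/K$, $w/(4K)$, $128r/K$ and $4r$. All of this holds with probability at least $1-(2K)^{-10}$. The rest of the proof is deterministic.

\medskip\textbf{Step 2:} \emph{Local comparisons.}

Let $f$ be a function on the open sites of $\omega$ in $U$. Apply Lemma~\ref{lem:flat} in $b_1$ and then in $b_2$ to get $\tilde f$. Since $\gamma\ge3/8$, \eqref{eq:potter} gives
\begin{equation}\label{eq:flat}
\sup|\tilde f-f|\le CK^{1/50}a_n\|f\|_U\le K^{-1/3}a_{Kn}\|f\|_U .
\end{equation}
Write $N_i=a_n\|\tilde f\|_{Q_5^i}$. We can choose the shift so that
\begin{equation}\label{eq:shift}
\|(N_i)_i\|_{\ell^p}\le(1+Cw)\,a_n\|f\|_U .
\end{equation}
This is clear for $p=\infty$. For $p=2$, note that each edge lies in at most four boxes $Q_5^i$, and that it lies in more than one for at most two of the $1/(16w)$ shifts. Averaging over the shifts gives \eqref{eq:shift}.

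For each tile there is a function $g_i$ on the open sites of $\omega'$ in $Q_2^i$ such that
\begin{equation}\label{eq:gi}
a_{n'}\|g_i\|_{Q_2^i}\le\lambda N_i,\qquad|g_i(x'_e)-\tilde f(x_e)|\le2K^{-1/4}N_i
\end{equation}
for all occupied fine ports $e\subset Q_2^i$. If the tile is not bad for either configuration, this is Lemma~\ref{lem:events}. Otherwise $N_i=0$, and Lemma~\ref{lem:port} lets us take $g_i$ constant on each cluster.

\medskip\textbf{Step 3:} \emph{Patching.}

Divide each tile into boxes of side $w/(4K)$, and take the maximum of their cutoff functions in $\omega'$. Dividing by the sum over all tiles gives a partition of unity $(\chi_i)$ on the open sites of $V$. The function $\chi_i$ is supported in $Q_{1/2}^i$, and \eqref{eq:potter} gives $a_{n'}\|\chi_i\|_V\le Cw^{-6}$. Put $g=\sum_i\chi_ig_i$ on clusters that contain a fine representative, and $g=0$ on the other clusters.

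Let $y\in Q_1^i\cap Q_1^{j}$ lie in a cluster of the first kind. By Lemma~\ref{lem:port} it is joined within distance $40r/K$ to a fine representative $x'_e$. Tameness gives $|g_i(y)-g_i(x'_e)|\le K^{-1}N_i$, and similarly for $j$. With \eqref{eq:gi} this yields
\begin{equation}\label{eq:mismatch}
|g_i(y)-g_j(y)|\le3K^{-1/4}(N_i+N_j).
\end{equation}
For an edge $xy$ of such a cluster with $y\in Q_0^j$,
\[
g(x)-g(y)=\sum_i\chi_i(x)\big(g_i(x)-g_i(y)\big)+\sum_i\big(\chi_i(x)-\chi_i(y)\big)\big(g_i(y)-g_j(y)\big).
\]
Bound the first sum by convexity and \eqref{eq:gi}, and the second by \eqref{eq:mismatch}. Using \eqref{eq:shift}, $w^{-6}K^{-1/4}\le w$ and $\lambda\ge1/2$, we get
\[
a_{n'}\|g\|_V\le\big(\lambda+Cw^{-6}K^{-1/4}\big)\|(N_i)_i\|_{\ell^p}\le\lambda(1+Cw)\,a_n\|f\|_U .
\]
This is the required bound $a_{Kn'}\|g\|_V\le\lambda'a_{Kn}\|f\|_U$.

\medskip\textbf{Step 4:} \emph{The values at the new ports.}

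Let $\bar e$ be an occupied port of level $2K$ in the box $Q_3$ of that level. Let $e\subset\bar e$ be a fine port containing $x_{\bar e}$. Regularity at $e$ joins $x_e$ to $x_{\bar e}$. The connection from $e$ to the distance that makes $\bar e$ occupied is a $(\tau/K)$-event, so it holds in $\omega'$ too. Regularity at $e$ and at $\bar e$ then joins $x'_e$ to $x'_{\bar e}$ by a path of diameter at most $4r$. By tameness and \eqref{eq:gi},
\[
|g(x'_{\bar e})-\tilde f(x_{\bar e})|\le Ca_n\|f\|_U\le K^{-1/3}a_{Kn}\|f\|_U .
\]
Together with \eqref{eq:flat}, the total error is at most $(2K)^{-1/4}a_{Kn}\|f\|_U$.
\end{proof}

\subsection{A lower bound for the comparison constant}

\begin{proof}[Proof of Proposition~\ref{prop:cal}]
Suppose that $\sH(n,n',K,\lambda)$ holds along a sequence with $K\to\infty$ and $\lambda\le1-\eps$. Let $X_n(t)$ be the largest diameter, for $\varrho/a_n$, of an open cluster contained in $[t,1-t]^2$. Choose $t\in(0,1/2)$ so that almost surely no limiting cluster is at distance exactly $t$ from $\partial[0,1]^2$. By Lemma~\ref{lem:tame} and \eqref{eq:potter}, clusters of small diameter in the plane are uniformly small for $\varrho/a_n$, with high probability. So by (M3), $X_n(t+o(1))$ and $X_{n'}(t+o(1))$ converge in law to the same random variable $X$, and $0<X<\infty$ almost surely.

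Use the coupling in $\sH$. By \eqref{eq:predict}, with probability tending to $1$ both configurations are regular and have the same $Z$. By Lemma~\ref{lem:port} and tameness, $X_n(t)$ is attained up to $o(1)$ by two representatives $x_e,x_{e'}$ in one cluster. By the same lemma, $x'_e$ and $x'_{e'}$ lie in one cluster of $\omega'$, which is contained in $([t,1-t]^2)^{+Cr}$. Apply the comparison to a function attaining $\varrho(x_e,x_{e'})$. With probability tending to $1$ this gives
\[
X_n(t)\le(1-\eps)X_{n'}(t-Cr)+o(1).
\]
Hence $X$ is stochastically dominated by $(1-\eps)X$, which is impossible.
\end{proof}

\end{document}
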